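# Nilpotent singularities unfold arbitrary dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth map of a cube into its interior is approximated, in any $C^r$ norm, by first-return maps in every generic unfolding of the $n$-dimensional nilpotent singularity of codimension $n$, once $n$ is large. We also prove that these unfoldings contain uniformly hyperbolic strange attractors with $k$ positive Lyapunov exponents for every $k\le cn$, where $c>0$ is an absolute constant. This order of growth is optimal. Both results come from a universality theorem for the scalar equation $P(d/dt)u=u^2$, in which only the polynomial $P$ can be chosen.

## 1. Introduction

A generic equilibrium with $n$ zero eigenvalues is a *nilpotent singularity of codimension $n$*. By [3, Lemma 2.1] (see also [2, Lemma 3.1]), its generic unfoldings can be written as

$$
\dot u_k=u_{k+1}\quad(1\le k<n),\qquad 
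\dot u_n=\mu_1+\sum_{k=2}^n\mu_ku_k+u_1^2+h(u,\mu). \tag{1}
$$

Here $h$ is smooth, and $h$, $D_uh$ and $\partial_{u_1}^2h$ vanish at $u=0$. In this paper a *generic unfolding* is any family of this form.

### Previous results

For $n=3$, Ibáñez and Rodríguez [4] proved that generic unfoldings contain Shil'nikov homoclinic orbits, and hence Hénon-like strange attractors with one positive Lyapunov exponent. Baldomá, Ibáñez and Seara [1] later obtained Shil'nikov orbits from a singularity of codimension two.

For $n=4$, Barrientos, Ibáñez and Rodríguez [2] found bifocal homoclinic orbits. They suggested that complexity should grow with the dimension, and that strange attractors with more than one positive exponent could appear. Rodrigues [9] showed that fields in the four-dimensional unfolding can be $C^1$-approximated by fields with Hénon-type attractors, and asked for two-dimensional attractors. Such attractors have been constructed for piecewise linear models of the expected return maps [8]. In the survey [10], their emergence from singularities remains a proposed scenario. To my knowledge, neither an attractor with two positive exponents nor a uniformly hyperbolic strange attractor was known in (1), for any $n$.

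Universality theorems are known when the system may be perturbed freely [11, 13, 6]. They are also known when one controls a nonlinearity or a full matrix of couplings [7, 14]. These results do not apply to (1). After rescaling, its nonlinearity is one fixed square, and only the $n$ eigenvalues can be adjusted.

### New results

A property *occurs* in (1) if, for every neighbourhood $U$ of $u=0$, every neighbourhood of $\mu=0$ contains a nonempty **open** set of parameters for which the field restricted to $U$ has that property.

**Theorem A.** *There is an absolute constant $C_1$ such that, whenever $k\ge1$ and $n\ge C_1k$, a transitive uniformly hyperbolic attractor with exactly $k$ positive Lyapunov exponents occurs in every generic unfolding (1). It is a suspension of the product of $k$ Smale–Williams solenoids.*

A hyperbolic attractor of a flow in $\mathbb R^n$ has at most $n-2$ positive exponents, so linear growth is optimal.

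Let $I=[-1,1]$. We use maximum norms and the induced norms on derivatives. Let $F:I^d\to\operatorname{int}I^d$ be $C^r$, with $r\ge1$. A vector field on an open subset of $\mathbb R^n$ *$(r,\varepsilon)$-realizes* $F$ if it is transverse to an affinely embedded cube $\Sigma\cong I^d\times I^{n-1-d}$ whose first-return map $\Pi$ is everywhere defined, takes values in the interior of the cube, and satisfies

$$
\|\Pi-F^\circ\|_{C^r}<\varepsilon,\qquad F^\circ(x,x^\perp)=(F(x),0).
$$

The map $F$ need not be invertible.

**Theorem B (universality).** *For all $F,r,\varepsilon$ there is $n_0$ such that, for $n\ge n_0$, $(r,\varepsilon)$-realization of $F$ occurs in every generic unfolding (1).*

*Likewise, let $(F_\alpha)_{\alpha\in I^p}$ be a $C^r$ family. For large $n$, every generic unfolding has analytic reparametrizations $\alpha\mapsto\mu(\alpha)$, arbitrarily near $0$, whose return maps are $\varepsilon$-close to $F_\alpha^\circ$ in $C^r$, jointly in the point and in $\alpha$.*

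**Theorem C.** *Let $f$ be a smooth diffeomorphism of a closed manifold $\mathcal M$, and let $\mathcal U$ be a $C^r$ neighbourhood of $f$. For all large $n$, the following occurs in every generic unfolding: there is an attracting invariant $C^r$ manifold with a global cross-section diffeomorphic to $\mathcal M$, whose return map belongs to $\mathcal U$.*

Thus every robust phenomenon of smooth diffeomorphisms of closed manifolds is born from nilpotent singularities. This includes all hyperbolic attractors, robust homoclinic tangencies, robust heterodimensional cycles and robustly transitive nonhyperbolic dynamics.

The dimensions given by the proof are very large. Whether two positive exponents already occur for $n=4$ remains open.

All three theorems follow from one statement. A real polynomial map has *complexity at most $s$* if each component is a sum of at most $s$ monomials, each of degree at most $s$ and with coefficient of modulus at most $s$.

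**Theorem D.** *For all $s,r\ge1$ and $0<\varepsilon<1$ there is $C_0$ with the following property. Suppose that $F:\mathbb R^d\to\mathbb R^d$ has complexity at most $s$, that $|F|\le1-\varepsilon$ on $I^d$, and that $n\ge C_0d$. Then, for some real polynomial $P$ of degree $n$, the equation*

$$
P(d/dt)\,u=u^2 \tag{2}
$$

*$(r,\varepsilon)$-realizes $F$.*

### Method

We place roots of $P$ near widely separated points of the imaginary axis. Averaging then turns (2) into a network of resonant three-wave interactions. Further, strongly stable roots let us prescribe one coupling constant for each mode (§6). We design a network that computes $F$ (§§3–5).

Averaging alone would leave a neutral direction, the phase of the fast oscillation relative to the slow dynamics, and this would rule out hyperbolicity. We remove it by locking the two time scales through $m$ successive halvings of frequency. This costs $O(m)$ modes and separates the time scales by $2^m$, which dominates all other losses.

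Building circuits from quadratic interactions is in the spirit of Tao [12]. Obtaining one-way coupling by interference is an idea from optics [5], and halving chains are classical in electronics.

## 2. Conventions

Sections 2–7 prove Theorem D. Fix $s,r,\varepsilon$ and $F$. Take an integer $m\ge d$ and put

$$
\Omega=2^m,\qquad \rho=2^{-\sqrt m},\qquad \varepsilon_1=\varepsilon/(2r^r).
$$

Constants $C$ and implied constants depend only on $s,r,\varepsilon$. They never depend on $m$, $d$ or $n$. We write $O^*(A)$ for $O(m^CA)$, and $o(1)$ refers to $m\to\infty$. A quantity is *moderate* if its modulus is at most $\Omega^{o(1)}$. We prove the conclusion for $m\ge m_0(s,r,\varepsilon)$ and all $n\ge Cm$. Taking $m=\max(d,m_0)$ then gives the theorem.

If $P$ has simple roots $\lambda$, put $P_\lambda(z)=P(z)/(z-\lambda)$ and $z_\lambda=P_\lambda(d/dt)u/P'(\lambda)$. By Lagrange interpolation these are linear coordinates, in which (2) reads

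$$
\dot z_\lambda=\lambda z_\lambda+\frac{u^2}{P'(\lambda)},\qquad u=\sum_\lambda z_\lambda. \tag{3}
$$

Real states satisfy $z_{\bar\lambda}=\overline{z_\lambda}$.

We also allow complex states, so that $C^r$ bounds follow from Cauchy estimates. Each complex variable $w$ has a partner $w^*$, which equals $\bar w$ on real states but is otherwise independent. Its equation is obtained by conjugating coefficients and exchanging starred and unstarred variables. All hypotheses and estimates apply to both partners. For signed indices, $w_{-j}=w_j^*$. The imaginary unit is $\mathrm i$.

## 3. A model with a frequency divider

**Lemma 1.** *There is a system of differential equations for*

$$
X=(X_1,\dots,X_{d+m})=(x+\mathrm ix',\zeta_0,\dots,\zeta_{m-1}),\qquad x,x'\in\mathbb C^d,
$$

*where $(x+\mathrm ix')^*=x-\mathrm ix'$, with the following properties.*

*(a) Each $\dot X_a$ is a sum of $O(1)$ monomials*

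$$
q\,e^{\mathrm i\ell t}X_{b_1}\cdots X_{b_\kappa}, \tag{4}
$$

*with signed indices $b_i$, integers $\ell,\kappa=O(1)$, and $1\le|q|\le C$.*

*(b) Give $X_a$ the offset $o_a=0$ for $1\le a\le d$, give $\zeta_j$ the offset $2^j$, and set $o_{-a}=-o_a$. Every monomial (4) of $\dot X_a$, $a>0$, satisfies*

$$
o_{b_1}+\dots+o_{b_\kappa}-o_a-\ell\in\{0,-\Omega\}. \tag{5}
$$

*(c) Suppose that $|x|,|x'|\le2$ and $|\zeta_j-1|\le1/10$ at $t=0$. Then $X=O(1)$ and $|\zeta_j-1|\le1/10$ on $[0,2\pi]$. At $t=2\pi$, each of $|x-F(x(0))|$, $|x'|$ and $40|\zeta_j-1|$ is at most $\varepsilon_1$.*

*Proof.* Start with

$$
\dot x=\beta_2(t)(x'-x),\qquad \dot x'=\beta_1(t)(F(x)-x')-\beta_3(t)x',
$$

where $\beta_1,\beta_2,\beta_3\ge0$ are continuous and supported in $(1,2)$, $(3,4)$ and $(5,6)$, respectively. The system moves $x'$ towards $F(x)$, then $x$ towards $x'$, and then $x'$ towards $0$. If the integrals of the $\beta_i$ are large constants, the final error is at most $\varepsilon_1/2$.

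On a fixed polydisc, $F$ and $DF$ are bounded independently of $d$. By Gronwall's inequality, the assertions of (c) about $x,x'$ therefore survive small complex $L^1$ perturbations of the $\beta_i$, uniformly in $d$. Replace each $\beta_i$ by a close real trigonometric polynomial. Then replace $e^{\mathrm i\ell t}$ by $(e^{\mathrm it}\zeta_0)^\ell$, and $e^{-\mathrm i\ell t}$ by $(e^{-\mathrm it}\zeta_0^*)^\ell$, for $\ell>0$. Add the equations

$$
\dot\zeta_j=\Gamma\zeta_j^*(\zeta_{j+1}-\zeta_j^2)\quad(0\le j<m),\qquad \zeta_m\equiv1.
$$

Let $E$ be the maximum of all $|\zeta_j-1|$ and $|\zeta_j^*-1|$. While $E\le1/10$,

$$
|\dot\zeta_j+2\Gamma(\zeta_j-1)|\le\Gamma(E+4E^2+E^3)\le\tfrac32\Gamma E.
$$

Hence $E(t)\le e^{-\Gamma t/2}/10$. The substitution thus changes the $\beta_i$ by $O(1/\Gamma)$ in $L^1$, and a large constant $\Gamma$ gives (c).

The left side of (5) is zero for every monomial except $\Gamma\zeta_{m-1}^*$, for which it is $-\Omega$. To obtain $|q|\ge1$, write any small coefficient as $(q+2)-2$ and split the monomial in two. ∎

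## 4. The resonant network

The network has a finite set $J$ of modes, in opposite pairs $\pm j$. The *signals* carry out the computation. The remaining modes form the *bank* and will have almost constant amplitudes. Only certain bank modes, the *pumps*, resonate with signals.

### 4.1. Labels

Each signal or pump $j$ has a *label* $[j]$, an integer linear form in formal symbols, with $[-j]=-[j]$.

Each $X_a$ is a signal. Its label is a symbol $e_a$, and $e_{-a}=-e_a$. For each monomial (4) of $\dot X_a$, $a>0$, introduce new symbols $f_{-1},f_0,\dots,f_{2\kappa},g_0,g_1,g_2$. Put $S=3\kappa$, and introduce new signals $y_0,\dots,y_S,v_0,v_1,v_2$ with labels

$$
[y_{3i}]=f_{2i},\qquad [y_{3i+1}]=f_{2i}+e_{b_{i+1}},\qquad [y_{3i+2}]=f_{2i+1},\qquad [v_l]=g_l.
$$

For $0\le i<\kappa$ and $l=0,1,2$, introduce pumps with labels

$$
f_{-1},\quad f_0-f_{-1},\quad f_{2i+1}-f_{2i}-e_{b_{i+1}},\quad f_{2i+2}-f_{2i+1},\quad g_l-f_{2\kappa},\quad g_l-e_a.
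$$

The pumps $g_l-e_a$ are the *output pumps*. We have the relations

$$
\begin{aligned}
[y_0]&=f_{-1}+(f_0-f_{-1}),& [y_i]&=[y_{i-1}]+[\chi_i]\quad(1\le i\le S),\\
[v_l]&=[y_S]+(g_l-f_{2\kappa}),& [v_l]&=[X_a]+(g_l-e_a),
\end{aligned} \tag{6}
$$

where $\chi_{3i+1}=X_{b_{i+1}}$ and the other $\chi_i$ are pumps. The chain $y_i$ will multiply the factors of the monomial, and the $v_l$ will deliver the product to $X_a$.

All labels are distinct and nonzero. No signal label is proportional to a pump label.

**Lemma 2.** *Up to order and overall sign, (6) lists all triples of labels with sum zero, repetitions allowed.*

*Proof.* Ignore the symbols $e_a$. Each label becomes an oriented edge in a multigraph whose vertices are $0$ and the other symbols. The labels $\pm e_a$ become loops. A zero-sum triple must consist of three loops, or a loop and two parallel edges, or a triangle.

Three labels $\pm e_a$ cannot sum to zero. Distinct parallel edges occur only between $0$ and a vertex $f_{2i}$ with $i<\kappa$, or a vertex $g_l$. Call these vertices *double*. Each such pair of edges determines the loop and gives a relation in (6).

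The edges avoiding $0$ form a forest, and none of them joins two double vertices. A triangle therefore consists of a forest edge and two edges to $0$, one of which is uniquely determined. The zero-sum condition determines the other. So each forest edge lies in at most one zero-sum triple, and (6) lists one for each. ∎

### 4.2. Frequencies

We extend the offsets to all signals and pumps, with $o_{-j}=-o_j$. Output pumps get the offset (5). All other pumps, and $y_0$, get offset $0$. The offset of $y_i$ is the sum of those of $y_{i-1}$ and $\chi_i$. Each $v_l$ has the offset of $y_S$. All offsets are integers of size $O(\Omega)$.

Let $L$ be the power of two with $\sqrt m\le L<2\sqrt m$, and put

$$
M=L^8,\qquad W=5M\Omega.
$$

For each pump $p$ listed above, introduce one more symbol $\sigma_p$. We will give every symbol an integer value in $[1,M]$. Signals and pumps then get the integer frequencies

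$$
\omega_j=\Omega[j]+o_j.
$$

For a pump, $k_p=\omega_p/\Omega$ is an integer.

Define $B_0\subset\mathbb Z\setminus\{0\}$ to consist of the following numbers and their negatives:

* the *core* numbers $jL^i$, for $1\le j<L$ and $0\le i\le8$;
* the nonzero *truncations* $L^i\lfloor k/L^i\rfloor$, for $0\le i\le8$, of all numbers $k=\sigma_p$ and $k=|k_p-\sigma_p|$.

For large $m$ these numbers are less than $L^9$. Each $k\in B_0$ is a mode, with frequency $k\Omega$. Identifying $p$ with $k_p$, the bank is $B=B_0\cup\{\pm k_p\}$. Altogether $|J|=O(m)$.

**Lemma 3.** *For large $m$, the symbols can be given values such that:*

1. *$\Omega\le|\omega_j|\le W$, and the frequencies of distinct modes differ by at least $\Omega$;*
2. *every triple of modes that contains a signal and does not come from (6) has frequency sum of modulus at least $\Omega$;*
3. *every interval of length $W/L$ contains $O(L)$ frequencies.*

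*Proof.* Choose the values independently and uniformly. Let $\phi_0,\dots,\phi_t$, with $t\le2$, be linearly independent integer forms involving $O(1)$ symbols with bounded coefficients. Conditioning on all but $t+1$ suitable symbols shows that each value of $(\phi_0,\dots,\phi_t)$ has probability at most $M^{-t-1}$. The vector $(\phi_1,\dots,\phi_t)$ takes $O(M^t)$ values. Hence, for any function $G$,

$$
\mathbb P\big(|\phi_0-G(\phi_1,\dots,\phi_t)|\le C\big)=O(1/M). \tag{7}
$$

Consider a triple as in item 2, with elements of $B_0$ indexed by their $O(m)$ defining expressions. Let $\phi_0$ be the sum of the labels of its signals and pumps. By Lemma 2, $\phi_0=0$ only if the triple consists of two opposite signals and an element of $B_0$. In that case item 2 is immediate.

Otherwise, each member from $B_0$ is a constant or a function of one form $\sigma_p$ or $[p]-\sigma_p$. The nonzero form $\phi_0$ contains no $\sigma_p$. It can therefore lie in the span of these forms only if they are $\sigma_p$ and $[p]-\sigma_p$ for the same $p$, and $\phi_0$ is proportional to $[p]$. But then $\phi_0$ is a single signal label, which is impossible. Thus (7) applies.

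The same argument treats the single modes and the pairs in item 1 that involve a signal or a pump. For the others, and for the upper bound $W$, item 1 is immediate. The total failure probability is $O(m^3/M)=o(1)$.

For item 3, the core has $O(L)$ elements. Every other frequency is within $O(W/L)$ of $\pm\Omega\phi$, where $\phi$ is a label, a form $\sigma_p$, or a form $[p]-\sigma_p$. Each form accounts for $O(1)$ frequencies.

Reveal the symbols one at a time, starting with the $e_a$. Each symbol completes $O(1)$ forms, in which it has coefficient $\pm1$. Fix an interval of length $O(M/L)$. Given the past, the probability that some newly completed form lands in it is $O(1/L)$. The total number $N$ of forms in the interval therefore satisfies

$$
\mathbb E\,e^N\le(1+O(1/L))^{O(m)}=e^{O(L)}.
$$

So $N\le CL$ except with probability at most $e^{-L}$. A union bound over $O(L)$ intervals finishes the proof. ∎

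Fix such values. The *network equations* are

$$
\dot w_j=\gamma_jw_j+c_j\sum_{|\omega_k+\omega_{k'}-\omega_j|<\Omega}w_kw_{k'}\,e^{\mathrm i(\omega_k+\omega_{k'}-\omega_j)t}, \tag{8}
$$

with the sum over ordered pairs. By Lemma 3, its terms come exactly from the identities $k+k'=j$ in $B$ and from (6). Their exponents vanish, except for the last relation of (6), where $\omega_{v_l}-\omega_{X_a}-\omega_p=\ell$.

We now choose real numbers $\gamma_j=\gamma_{-j}$ and nonzero numbers $c_j=\overline{c_{-j}}$. Put $\eta=e^{2\pi\mathrm i/3}$.

### 4.3. Coefficients of the bank

The modes $\pm1,\pm2$ will form a self-sustained oscillator. Every other bank mode will be driven by much larger modes.

Let $K=9\log_2L$. The core numbers $\pm2^i$, $0\le i<K$, have *level* $0$. Inductively, an element of $B_0$ not yet assigned a level has level $\nu$ if it is a sum of two elements of lower level.

A core number with at most $2^\nu$ binary ones has level at most $\nu$. Each truncation is reached by adding at most nine core numbers, with all partial sums in $B_0$. So all levels in $B_0$ are smaller than some integer $\nu_*=\log_2\log_2m+O(1)$. Give the pumps level $\nu_*$. They too are sums of two elements of lower level, since $k_p=\sigma_p+(k_p-\sigma_p)$.

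Define heights by $H(\pm2^i)=i$, and by $H(k)=3^\nu K$ on level $\nu\ge1$. The largest height is $H_*=3^{\nu_*}K=O(\log^3m)$. Put

$$
A_k=\rho^{3(H(k)-H_*)}.
$$

This equals $1$ on pumps. For the output pumps $\pm(g_l-e_a)$, set $A_k=\eta^{\pm l}$ instead. All $A_k$ are moderate, and $|A_k|\ge1$.

A *parent pair* of $j\in B$ is an ordered pair $(k,k')\in B^2$ that minimizes $H(k)+H(k')$ subject to $k+k'=j$. The definition of $H$ gives three cases.

* The parents of $\pm1$ are $\pm2$ and $\mp1$.
* Both parents of $\pm2^i$, $i\ge1$, equal $\pm2^{i-1}$.
* On a level $\nu\ge1$, both parents have lower level, because $2\cdot3^{\nu-1}K<3^\nu K$.

In particular, parents are never pumps, and every line of ancestors reaches $\pm1$ in $O(\log m)$ steps.

Let $N_j$ be the number of parent pairs of $j$, and let $A_j^\circ\ge\rho^{-3}$ be their common value of $A_kA_{k'}$. Every other bank pair with sum $j$ has $|A_kA_{k'}|\le\rho^3A_j^\circ$. Set

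$$
\gamma_{\pm1}=m,\qquad \gamma_j=-1/\rho\quad(j\ne\pm1),\qquad c_j=-\frac{\gamma_jA_j}{N_jA_j^\circ}.
$$

We write bank amplitudes as $w_j=A_j(1+\xi_j)$.

### 4.4. Coefficients of the signals

We use the name of a signal also for its amplitude. Set

$$
(\gamma,c)=\begin{cases}(0,\ 1/2)&\text{for }X_a,\\ (-m,\ 1/2)&\text{for }y_i,\\ (-m,\ q\eta^lm^{S+2}/6)&\text{for }v_l.\end{cases}
$$

For each monomial, make the invertible linear change of variables

$$
Y_i=m^{i+1}y_i,\qquad V_0=m^S\sum_lv_l,\qquad V_1=\frac1q\sum_l\eta^{-l}v_l,\qquad V_2=\frac1{qm^{S+1}}\sum_l\eta^{-2l}v_l.
$$

For every $j\in J$, the numbers $\gamma_j$, $c_j$ and $1/c_j$ are moderate.

## 5. The network follows the model

Call initial data *admissible* if $X$ satisfies the hypothesis of Lemma 1(c) and

$$
|Y_i|,|V_l|\le4m^{1/4},\qquad |\xi_j|\le4\rho,\qquad \xi_1=\xi_{-1}.
$$

Let $X^{\rm mod}$ be the solution of the model with the same initial value of $X$.

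**Proposition 4.** *Let $w:[0,T]\to\mathbb C^J$, with $T\le2\pi$, be a $C^1$ curve with admissible initial data. Suppose that it satisfies (8) up to an error of at most $\Omega^{-1/5}$. For large $m$,*

$$
\xi_j=O^*(\rho e^{-2mt}+\rho^{3/2}),\qquad X-X^{\rm mod}=O(m^{-3/4}),\qquad Y_i,V_l=O(1+m^{1/4}e^{-mt/2}).
$$

*Proof.* By continuity it suffices to prove these estimates on any initial interval where the weaker bounds

$$
|\xi_j|\le\rho^{3/4},\qquad |X-X^{\rm mod}|\le1,\qquad |Y_i|,|V_l|\le m^{1/2}
$$

hold. On such an interval all signals and pumps are $O^*(1)$.

*The bank.* In the equation of $j\in B$, the products that do not come from parent pairs total $O^*(\rho^3A_j^\circ)$. This includes those from (6). Since $|\xi_k\xi_{k'}|\le\rho^{3/2}$, we obtain

$$
\begin{aligned}
\rho\dot\xi_j&=-\xi_j+\frac1{N_j}\sum_{\text{parent pairs}}(\xi_k+\xi_{k'})+O^*(\rho^{3/2})\qquad(j\ne\pm1),\\
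\dot\xi_{\pm1}&=m(\xi_{\pm1}-\xi_{\mp1}-\xi_{\pm2})+O^*(\rho^{3/2}).
\end{aligned} \tag{9}
$$

The quantities $\theta_\pm=\xi_{\pm2}-2\xi_{\pm1}$ satisfy $\rho\dot\theta_\pm=-\theta_\pm+O^*(\rho^{3/2})$. Hence $\int|\theta_\pm|\,dt=O^*(\rho^{3/2})$. Moreover,

$$
\dot\xi_{\pm1}=-m(\xi_1+\xi_{-1})-m\theta_\pm+O^*(\rho^{3/2}).
$$

Take the sum and the difference of these two equations, and use $\xi_1(0)=\xi_{-1}(0)$. This gives $\xi_{\pm1}=O^*(E)$, where $E(t)=\rho e^{-2mt}+\rho^{3/2}$.

For large $m$ we have $\rho^{-1}\int_0^te^{-(t-t')/\rho}E(t')\,dt'\le2E(t)$. Suppose that all parents of $j$ satisfy $|\xi_k|\le AE$, with $A$ at least a suitable fixed power of $m$. Then (9) gives $|\xi_j|\le5AE$. There are $O(\log m)$ generations, so $\xi_j=O^*(E)$ for all $j$.

*The signals.* Replacing each pump amplitude by $A_p$ causes errors $O^*(\rho^{3/4})$. From now on read $\chi_i$ as $1$ when it is a pump, and put $y_{-1}\chi_0=Y_{-1}\chi_0=1$. Up to those errors, (6) and (8) give

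$$
\begin{aligned}
\dot y_i&=-my_i+y_{i-1}\chi_i+y_{i+1}\chi_{i+1}^*\qquad(i<S),\\
\dot y_S&=-my_S+y_{S-1}\chi_S+v_0+v_1+v_2,\\
\dot v_l&=-mv_l+\tfrac13q\eta^lm^{S+2}\big(y_S+\eta^le^{-\mathrm i\ell t}X_a\big).
\end{aligned}
$$

Since $\sum_l\eta^l=\sum_l\eta^{2l}=0$, the sum $v_0+v_1+v_2$ is not driven. This is what makes the coupling one-way. In the new variables, with errors $O(1/m)$,

$$
\begin{aligned}
m^{-1}\dot V_0&=-V_0,& m^{-1}\dot Y_i&=-Y_i+Y_{i-1}\chi_i+\mathbf 1_{i=S}V_0,\\
m^{-1}\dot V_1&=-V_1+Y_S,& m^{-1}\dot V_2&=-V_2+e^{-\mathrm i\ell t}X_a.
\end{aligned} \tag{10}
$$

The equation for $X_a$ contains $e^{\mathrm i\ell t}\sum_l\eta^{-l}v_l$ for each of its monomials. Its other terms are $O(m)$ products $y_iy_{i-1}^*$ or $y_i^*y_{i-1}$, each of modulus at most $m^{-2}$. Thus

$$
\dot X_a=\sum_{\text{monomials of }\dot X_a}q\,e^{\mathrm i\ell t}V_1+O(1/m). \tag{11}
$$

Solving (10) in the order $V_0,Y_0,\dots,Y_S,V_1,V_2$ shows that all these variables are $O(m^{1/4})$. By (11), $\dot X=O(m^{1/4})$.

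Put $\psi(t)=m^{1/4}(e^{-mt/2}+1/m)$. If $m^{-1}\dot U=-U+O(\psi)$ and $U(0)=O(m^{1/4})$, then $U=O(\psi)$. Apply this successively to

$$
V_0,\qquad Y_i-\chi_1\cdots\chi_i,\qquad V_1-X_{b_1}\cdots X_{b_\kappa},\qquad V_2-e^{-\mathrm i\ell t}X_a.
$$

This is allowed because the subtracted terms have derivatives $O(m^{1/4})=O(m\psi)$. We obtain the stated bounds on $Y_i$ and $V_l$.

It also follows that (11) is the model equation with an error $O(\psi)$, whose integral is $O(m^{-3/4})$. The model has Lipschitz constant $O(1)$ on bounded polydiscs, so Gronwall's inequality finishes the proof. ∎

## 6. Prescribing the couplings with stable roots

In (3), the couplings $1/P'(\lambda)$ are determined by the roots. The next proposition shows that $O(m)$ extra roots suffice to set them to the values $c_j$.

**Proposition 5.** *For large $m$ and every $n\ge Cm$, there is a real polynomial $P$ of degree $n$ with simple roots such that:*

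1. *$\lambda_j=\gamma_j+\mathrm i\omega_j$ is a root for every $j\in J$, and $1/P'(\lambda_j)=c_j(1+O(\Omega^{-1/3}))$;*
2. *the other roots, called auxiliary, satisfy $\operatorname{Re}\lambda\le-\Omega^{1/3}$ and $|\operatorname{Im}\lambda|\le2W$;*
3. *the sum of $1/|P'(\lambda)|$ over the auxiliary roots is moderate.*

*Proof.* We first complete the frequencies to a set that follows the arcsine law. The points $W\sin(\pi i/2L)$, $|i|\le L$, divide $[-W,W]$ into $2L$ intervals of equal arcsine measure. Assign the endpoints symmetrically. The lengths of these intervals lie between $W/L^2=5L^6\Omega$ and $2W/L$.

By Lemma 3, each interval contains at most $Q=O(L)$ frequencies. There is room to add *dummy frequencies* in opposite pairs so that each interval contains exactly $Q$ points and all points remain $\Omega$-separated. The total number of points is $N=2LQ=O(m)$. For dummy indices set $\gamma_j=-\Omega^{1/2}$, $c_j=1$ and $\lambda_j=\gamma_j+\mathrm i\omega_j$.

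We use the classical identity

$$
\int_{-1}^1\log|x-y|\,\frac{dy}{\pi\sqrt{1-y^2}}=-\log2\qquad(|x|\le1).
$$

Take $x=\omega_j/W$, and replace the logarithm by $\varphi(y)=\log\max(|x-y|,\Omega/W)$. This changes the integral by $O(\sqrt{\Omega/W})=O(m^{-2})$. The function $\varphi$ has total variation $O(\log m)$. Comparing interval by interval, $\sum_k\varphi(\omega_k/W)$ differs from $N$ times the integral by $O(Q\log m)$. Removing the term $k=j$ gives

$$
\sum_{k\ne j}\log\frac{|\omega_j-\omega_k|}{W}=-N\log2+O(\sqrt m\log m).
$$

Consequently, for a number $D>0$ independent of $j$,

$$
D_j:=\prod_{k\ne j}(\omega_j-\omega_k)^4=D\,\Omega^{o(1)}.
$$

Choose $a_j=\overline{a_{-j}}$ with

$$
a_j^3=\frac{\Omega^{3/2}D}{6c_jD_j},\qquad |\arg a_j|\le\pi/3.
$$

Then $|a_j|$ and $\operatorname{Re}a_j$ are both $\Omega^{1/2+o(1)}$. Define the real polynomial

$$
P_0(z)=\frac1{\Omega^{3/2}D}\prod_j\prod_{l=0}^3(z-\lambda_j+la_j).
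$$

Its roots are simple. They form clusters of radius $\Omega^{1/2+o(1)}$ about the $\Omega$-separated points $\mathrm i\omega_j$. At a root in cluster $j$, the factors from the other clusters have product $D_j(1+O(\Omega^{-2/5}))$. Therefore

$$
\frac1{P_0'(\lambda_j-la_j)}=(-1)^l\binom3l c_j\,\big(1+O(\Omega^{-2/5})\big).
$$

This proves the proposition for $n=4N$.

For $n>4N$, multiply $P_0$ by $\prod_{i=1}^{n-4N}(1+z/(iR))$. As $R\to+\infty$, the derivatives at the old roots tend to their old values. The derivatives at the new roots tend to infinity in modulus. So a sufficiently large $R$ works. ∎

## 7. Proof of Theorem D

Take $P$ from Proposition 5. In (3), write

$$
z_{\lambda_j}=e^{\mathrm i\omega_jt}w_j\quad(j\in J),\qquad z_\lambda=\frac{\Omega^{-1/4}}{P'(\lambda)}\,Z_\lambda\quad(\lambda\text{ auxiliary}).
$$

**The section.** Identify $w_j$ with $z_{\lambda_j}$, as at $t=0$. As affine coordinates on the real phase space, use $x$, $x'$, and the real and imaginary parts of

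$$
40(\zeta_j-1),\qquad m^{-1/4}Y_i,\qquad m^{-1/4}V_l,\qquad \xi_k/\rho,\qquad Z_\lambda. \tag{12}
$$

We take one variable from each conjugate pair, and a real root contributes one coordinate. Let $\Sigma$ be the unit cube in the hyperplane $\operatorname{Im}\xi_1=0$. Let $\mathcal D$ be the polydisc of radius $2$ in the complexified hyperplane $\xi_1=\xi_{-1}$. Points of $\mathcal D$ give admissible data with $|Z_\lambda|\le4$. All estimates below are uniform on $\mathcal D$.

**Averaging.** The conclusions of Proposition 4 imply $|w|\le R_m$ for some moderate $R_m\ge1$. Consider an initial subinterval of $[0,2\pi]$ on which $|w|\le2R_m$ and $|Z_\lambda|\le5$.

On this interval the auxiliary modes contribute at most $\Omega^{-1/4+o(1)}$ to $u$. Thus $u$ and $\dot w$ are moderate. From $\dot Z_\lambda=\lambda Z_\lambda+\Omega^{1/4}u^2$ we get

$$
|Z_\lambda(t)|\le4e^{-\Omega^{1/3}t}+\Omega^{-1/12+o(1)}. \tag{13}
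$$

For $j\in J$,

$$
\dot w_j=\gamma_jw_j+c_j\sum_{k,k'\in J}w_kw_{k'}e^{\mathrm i(\omega_k+\omega_{k'}-\omega_j)t}+O(\Omega^{-1/4+o(1)}).
$$

Let $G_j(t)$ be the integral from $0$ to $t$ of the terms of this sum that are absent from (8), including the factor $c_j$. They oscillate with frequency at least $\Omega$. One integration by parts gives $G_j=O(\Omega^{-1+o(1)})$.

Hence $w-G$ has the same initial data as $w$ and satisfies (8) with error at most $\Omega^{-1/5}$. Proposition 4 applies to $w-G$. Together with (13), it strictly improves the assumed bounds. The solution therefore exists on all of $[0,2\pi]$, and the conclusions of Proposition 4 hold for $w$ itself.

In particular, at $t=2\pi$,

$$
\xi_k=O^*(\rho^{3/2}),\qquad Y_i,V_l=O(1),\qquad X=X^{\rm mod}+o(1),\qquad Z_\lambda=o(1). \tag{14}
$$

**The return time.** Put $\tau_0=\rho^{5/4}/\Omega$, so that $W\tau_0=O^*(\rho^{5/4})$. Continue the solution in complex time along the segments from $2\pi-2\tau_0$ to $2\pi+\tau$, for $|\tau|\le\tau_0$.

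The $\omega_j$ are integers, so $e^{\mathrm i\omega_jt}=1+O^*(\rho^{5/4})$ on these segments. Every forward increment $\Delta$ along a segment has $\operatorname{Re}\Delta\ge0$ and $|\Delta|\le3\tau_0$. Hence $|e^{\lambda\Delta}|\le2$ for every auxiliary root.

Variation of constants and the same continuity argument show that the solution exists on the segments. It is holomorphic in $\tau$ and in the initial point. Moreover $w(2\pi+\tau)=w(2\pi)+O(\Omega^{-1/2})$ and $Z_\lambda=o(1)$.

The solution lies in the complexified hyperplane when the two bank modes $\pm1$ have equal $z$-coordinates. By (14), this condition has the form

$$
2\mathrm i\sin(\Omega\tau)+O^*(\rho^{3/2})=0.
$$

By Rouché's theorem it has exactly one solution in $|\tau|<\tau_0$, and that solution is simple. So $\tau$ is holomorphic in the initial point. By uniqueness it is real for real initial points.

We obtain a holomorphic map $\Pi$ from $\mathcal D$ to the hyperplane. Passing from $w(2\pi)$ to $z(2\pi+\tau)$ changes the signal coordinates by $O^*(\rho^{5/4})$, and the coordinates $\xi_k/\rho$ by $O^*(\rho^{1/4})$. Thus (12), (14) and Lemma 1(c) give

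$$
\sup_{\mathcal D}|\Pi-F^\circ|\le\varepsilon_1+o(1).
$$

On the unit cube, Cauchy's estimate bounds the $j$-th derivative by $j^j$ times this supremum, in any dimension. Hence $\|\Pi-F^\circ\|_{C^r}<\varepsilon$ for large $m$. In particular $\Pi(\Sigma)\subset\operatorname{int}\Sigma$.

**This is the first return.** Suppose that a real orbit starting in $\Sigma$ lies in $\Sigma$ at a time $t\in[0,2\pi+\tau]$. Then both $\zeta_j(t)$ and $e^{\mathrm i2^jt+\mathrm i\Omega[\zeta_j]t}\zeta_j(t)$ are within $1/10+o(1)$ of $1$.

The bank mode $1$ similarly gives $e^{\mathrm i\Omega t}=1+O^*(\rho)$. Since $[\zeta_j]$ is an integer of size $O^*(1)$, we also have $e^{\mathrm i\Omega[\zeta_j]t}=1+o(1)$. It follows that

$$
|\arg e^{\mathrm i2^jt}|\le1/4\qquad(0\le j\le m).
$$

By induction on $j$, the time $t$ is within $2^{-j}/4$ of $2\pi\mathbb Z$. So it is within $1/(4\Omega)$ of $0$ or of $2\pi$.

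In each of these two windows, $\operatorname{Im}\big(e^{\mathrm i\Omega t}(1+\xi_1(t))\big)$ has derivative at least $\Omega/2$, and so vanishes at most once. Hence $t=0$ or $t=2\pi+\tau$. The same derivative bound proves transversality. ∎

## 8. Proofs of Theorems A, B and C

### Passing to the unfolding

Scaling $u$ in (2), we may assume that $P(z)=z^n+p_{n-1}z^{n-1}+\dots+p_0$. The function $\hat u_1=u-p_0/2$ and its derivatives satisfy (1) with $h=0$ and parameters

$$
\hat\mu_1=-p_0^2/4,\qquad \hat\mu_{k+1}=-p_k\quad(1\le k<n).
$$

In an arbitrary family (1), make the standard rescaling [2, 3]

$$
u_k=\delta^{n+k-1}\hat u_k,\qquad \mu_1=\delta^{2n}\hat\mu_1,\qquad \mu_k=\delta^{n-k+1}\hat\mu_k\quad(k\ge2),
$$

and divide the field by $\delta$. The term $h$ becomes $\delta^{-2n}h$, which is $O(\delta)$ in every $C^r$ norm on compact sets.

By transversality and compactness, $(r,\varepsilon)$-realization is a $C^r$-open property of the field on a bounded region. It therefore holds for all small $\delta>0$ and all parameters near $\hat\mu$. Thus **every realization given by Theorem D occurs in every generic unfolding of the same dimension.**

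### Proof of Theorem B

Decrease $\varepsilon$ if necessary, approximate $F$ in $C^r$ by a polynomial map, and apply Theorem D.

For a family, approximate by a polynomial in $(x,\alpha)$, and let $\alpha$ range over the complex polydisc of radius $2$. Constants may now depend on this polynomial. Lemma 1 holds uniformly in $\alpha$, with polynomial coefficients $q(\alpha)$. The starred equations have coefficients $\overline{q(\bar\alpha)}$.

Split every coefficient as $(q+q_0)-q_0$ with a large constant $q_0$. The frequencies do not depend on $\alpha$, and the argument of each $c_j(\alpha)$ varies by less than $1/4$. The cube roots in Proposition 5 can then be chosen holomorphic in $\alpha$, with $|\arg a_j|\le\pi/3+1/12$. This still gives $\operatorname{Re}a_j=\Omega^{1/2+o(1)}$.

So $P$ and the coordinates (12) are holomorphic in $\alpha$, and $P$ is real for real $\alpha$. The complex estimates in §§5–7 never use that partner coefficients are conjugate. Hence $\Pi$ is jointly holomorphic, with the same bound. Apply Cauchy's estimate in all variables, and then rescale as above. ∎

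### Proof of Theorem A

Choose a smooth map $f:I^2\to\mathbb C\cong\mathbb R^2$, of modulus at most $1/2$, with

$$
f(Re^{\mathrm i\theta})=\tfrac12e^{2\mathrm i\theta}\qquad(1/4\le R\le3/4).
$$

Let $\tilde f$ be a polynomial map that is $\varepsilon$-close to $f$ in $C^1$. The product $F=\tilde f\times\dots\times\tilde f$ on $I^{2k}$ has complexity independent of $k$. By Theorem D, its $(1,\varepsilon)$-realization occurs whenever $n\ge2C_0k$.

Use the coordinates $\theta$ and $4R-2$ on each annulus. On the resulting domain $\mathcal N\cong\mathbb T^k\times I^{n-1-k}$, the return map has the form

$$
\Pi(\theta,y)=\big(2\theta+G_1(\theta,y),\,G_2(\theta,y)\big).
$$

Since we use maximum norms, an absolute choice of $\varepsilon$ ensures $\|G_1\|_{C^1},\|G_2\|_{C^1}\le1/10$. Being a first-return map, $\Pi$ is an embedding, and it maps $\mathcal N$ into its interior. Put $\Lambda=\bigcap_{j\ge0}\Pi^j(\mathcal N)$.

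The cone $|\delta y|\le|\delta\theta|$ is strictly invariant under $D\Pi$, and its vectors are expanded by a factor of at least $1.9$. The cone $|\delta\theta|\le|\delta y|$ is strictly invariant under $D\Pi^{-1}$, with expansion at least $10$. By the cone criterion, $\Lambda$ is uniformly hyperbolic with unstable dimension $k$.

For a full orbit $(\theta_j,y_j)$ in $\Lambda$, put

$$
\phi_j=\theta_j+\sum_{i\ge0}2^{-i-1}G_1(\theta_{j+i},y_{j+i}).
$$

Then $\phi_{j+1}=2\phi_j$. Conversely, let $(\phi_j)$ be a full orbit of the doubling map of $\mathbb T^k$. The equations

$$
\psi_j=\tfrac12\big(\psi_{j+1}-G_1(\phi_j+\psi_j,y_j)\big),\qquad y_j=G_2(\phi_{j-1}+\psi_{j-1},y_{j-1})
$$

define a contraction on bounded sequences with $|y_j|\le1$. Their unique solution gives the unique orbit $(\phi_j+\psi_j,y_j)$ corresponding to $(\phi_j)$.

This continuous bijection conjugates $\Pi|_\Lambda$ to the inverse limit of the doubling map of $\mathbb T^k$. That system is the product of $k$ solenoids, and it is topologically mixing. The union of the flow orbits through $\Lambda$ is therefore a transitive hyperbolic attractor. Every invariant probability measure on it has exactly $k$ positive Lyapunov exponents. ∎

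### Proof of Theorem C

Embed $\mathcal M$ in $\operatorname{int}I^d$, with tubular projection $\operatorname{pr}$. Choose a smooth $F:I^d\to\operatorname{int}I^d$ equal to $f\circ\operatorname{pr}$ near $\mathcal M$. Let $\Pi$ be the return map of an $(r+1,\varepsilon)$-realization from Theorem B.

Extend the projection by $\operatorname{pr}(x,x^\perp)=\operatorname{pr}(x)$, and let $\iota:\mathcal M\to\Sigma$ be the inclusion $x\mapsto(x,0)$. In this proof, constants depend only on $\mathcal M$, $f$ and $r$.

Fix a small $\delta>0$. Let $\mathcal K$ be the set of $C^{r+1}$ maps $\Phi:\mathcal M\to\Sigma$ with $\operatorname{pr}\circ\Phi=\mathrm{id}$ and $\|\Phi-\iota\|_{C^{r+1}}\le\delta$. For $\Phi\in\mathcal K$,

$$
\Pi\circ\Phi=\iota\circ f+O(\varepsilon)\quad\text{in }C^{r+1}.
$$

For small $\varepsilon$, the map $f_\Phi=\operatorname{pr}\circ\Pi\circ\Phi$ is thus a diffeomorphism $O(\varepsilon)$-close to $f$, and $\Phi^+=\Pi\circ\Phi\circ f_\Phi^{-1}$ belongs to $\mathcal K$.

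Near $\iota(\mathcal M)$, the map $F^\circ$ is constant on the fibres of $\operatorname{pr}$. Hence, for $z$ in the $\delta$-tube,

$$
|\Pi z-\Pi\Phi(\operatorname{pr}z)|\le\varepsilon|z-\Phi(\operatorname{pr}z)|.
$$

The map $\mathrm{id}-\Phi^+\circ\operatorname{pr}$ is uniformly Lipschitz and vanishes on the image of $\Pi\circ\Phi$. Therefore

$$
|\Pi z-\Phi^+(\operatorname{pr}\Pi z)|\le C\varepsilon\,|z-\Phi(\operatorname{pr}z)|. \tag{15}
$$

Taking $z$ in the image of another element of $\mathcal K$ shows that $\Phi\mapsto\Phi^+$ is a contraction in $C^0$. By the Arzelà–Ascoli theorem, its iterates converge in $C^r$ to an embedding $\Phi_\infty$. It satisfies $\Pi\circ\Phi_\infty=\Phi_\infty\circ f_\infty$, and $f_\infty\in\mathcal U$ for small $\varepsilon$.

By (15), the image of $\Phi_\infty$ attracts the tube exponentially. The union of the flow orbits through this image is the required manifold. ∎
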